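# Balanced Polarizations of Calabi–Yau Varieties and the Number of Singular Fibres of Calabi–Yau Manifolds with a Pencil

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the number of singular fibres of a pencil on a projective manifold with numerically trivial canonical class is bounded in terms of the dimension. Nothing is assumed about the general fibre or its polarizations. More generally, we bound the degree of the discriminant of a fibration on a Calabi–Yau variety. The main step replaces Zarhin's trick: every Calabi–Yau variety has a birational model with an ample $\mathbf Q$-divisor of bounded volume whose Seshadri constant at a general point exceeds one.

## 1. Introduction

An elliptic K3 surface has at most 24 singular fibres. Oguiso asked whether a similar bound holds for Calabi–Yau threefolds fibred by abelian surfaces, and he treated the case of potentially good reduction [Og]. Ohno answered the question [Oh, Theorem 8.1], as part of a programme to repair Hunt's bound for the Euler numbers of fibred Calabi–Yau threefolds. The degree of the relative polarization is not known in advance, and he removed it by Zarhin's trick.

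Engel, Filipazzi, Greer, Mauri and Svaldi [EFGMS] later proved that fibred Calabi–Yau threefolds are bounded. In higher dimensions they obtained birational boundedness of irreducible Calabi–Yau varieties whose fibres are abelian, or symplectic of a fixed deformation class. For these fibres, both [Oh] and [EFGMS] use the moduli of principally polarized abelian varieties. No substitute is known for general Calabi–Yau fibres, whose boundedness is itself open. In this paper we answer Oguiso's question for manifolds of every dimension and for all fibres.

**Definition 1.1.** A *Calabi–Yau variety* is a normal projective variety $X$ with canonical singularities and $K_X\sim0$. A *fibration* is a surjective morphism $f:X\to Z$ with connected fibres, where $Z$ is normal projective and $0<\dim Z<\dim X$. Its *discriminant* $\Sigma_f$ is the reduced divisorial part of the closure of
$$\{f(x)\mid x\in X_{\rm reg},\ f\text{ is not smooth at }x\}.$$

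**Theorem 1.1.** *For each $n\ge2$ there is an integer $s(n)$ with the following property. If $X$ is a smooth projective $n$-fold with $K_X\equiv0$, then every fibration $X\to\mathbf P^1$ has at most $s(n)$ singular fibres.*

This follows from a result for bases of any dimension.

**Theorem 1.2.** *Let $f:X\to Z$ be a fibration of a Calabi–Yau $n$-fold, and put $k=\dim Z$. Let $H$ be a very ample divisor on a normal projective variety $\hat Z$ isomorphic to $Z$ in codimension one, and put $v=H^k$. Then $\Sigma_f\cdot H^{k-1}\le C(n,v)$.*

**Corollary 1.1.** *If $Z$ is rationally connected, the number of components of $\Sigma_f$ is bounded in terms of $n$.*

The role of Zarhin's trick is taken by the next theorem. Here $\varepsilon$ denotes the Seshadri constant at a very general point.

**Theorem 1.3.** *Every Calabi–Yau $n$-fold $X$ is birational to a Calabi–Yau variety $\bar X$ with an ample $\mathbf Q$-divisor $\bar L$ such that*
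$$\varepsilon(\bar L)>1,\qquad \bar L^n\le C(n).$$
*Given $f$ and $H$ as in Theorem 1.2, one can instead arrange that $\varepsilon(\bar L)>1$ and $(P+D)^n\le C(n,v)$, where $P$ and $D$ are the pull-backs of $\bar L$ and $H$ to a common resolution.*

We call such a polarization *balanced*. Its denominator is not bounded, so the theorem does not say that Calabi–Yau varieties are bounded.

**Remark 1.1.** (1) For $n=3$, Theorem 1.1 is covered by the earlier boundedness theory (see [Oh], [EFGMS]). K. Xu [Xu] has announced bounds for all Betti numbers when $n\le4$. To our knowledge, no bound covering arbitrary fibres was available for $n\ge5$.

(2) The closest work in method is that of OpenAI [OA1], [OA2] and Hu–Liu–Shen [HLS]. They bound the canonical index and the transcendental cohomology of a Calabi–Yau variety, using the existence of good minimal models. Proposition 4.1 adapts their diagonal estimate. We apply it to auxiliary varieties of positive Kodaira dimension, and this is why we need the second part of Theorem 1.3. From these preprints, Theorems 1.1–1.3 use only the elementary Lemma 4.2. The abundance theorem enters only in Corollary 1.1.

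**Problem 1.1.** In Theorem 1.1, is $|e_{\rm top}(X)-2e_{\rm top}(F)|$ bounded, where $F$ is a general fibre? We bound the number of singular fibres, but not the contribution of each.

In §2 we study the fibration that appears when a polarization is far from balanced. In §3 we use it to improve the polarization and prove Theorem 1.3. In §4 we bound transcendental cohomology from above. In §5 we bound that of a double cover from below by the number of singular fibres. The two bounds are compared in §6.

### Notation and Conventions

We work over $\mathbf C$. The symbol $C(\cdots)$ denotes a constant depending only on its arguments.

- $A\preceq B$ means that $B-A$ is pseudo-effective.
- For nef $A$, $\varepsilon(A)$ is the infimum of $A\cdot\gamma/\operatorname{mult}_x\gamma$ over curves through a very general point $x$. Thus $A^{\dim Y}\cdot Y\ge\varepsilon(A)^{\dim Y}$ for subvarieties $Y\ni x$.
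- $\mu(A)$ is the supremum of $\operatorname{mult}_xS$ over effective $S\sim_{\mathbf Q}A$, for very general $x$. It is superadditive, and $\operatorname{vol}(A)\le\mu(A)^n$ in dimension $n$. If $A\preceq B$ and $B$ is big, then $\mu(A)\le\mu(B)$.
- Restrictions to subvarieties are computed on resolutions.
- For a rational map $h:X\dashrightarrow S$, the divisor $h^*M$ is obtained by pulling back to the graph and pushing forward to $X$.
- $K_{\mathcal F}=-c_1(\mathcal F)$ is the canonical class of a foliation $\mathcal F$.

We use freely that a divisor is pseudo-effective if and only if it is non-negative on covering families of curves [BDPP].

## 2. Fibrations defined by curves of small degree

In §§2–3, $X$ is a $\mathbf Q$-factorial terminal Calabi–Yau $n$-fold and $L$ is a big $\mathbf Q$-divisor on it.

By [BCHM], applied to a small effective multiple of $L$, there is an $L$-minimal model $\phi:X\dashrightarrow X_L$. This is a birational contraction onto a $\mathbf Q$-factorial Calabi–Yau variety, and $\phi_*L$ is semiample. Its ample model $(\bar X,\bar L)$ is again Calabi–Yau. Let $\pi:W\to X$ be a common resolution, which we replace by higher models when needed. The pull-back $P$ of $\bar L$ is the positive part of $\pi^*L$. We put $\varepsilon(L)=\varepsilon(P)$.

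The negativity lemma and the subadditivity of negative parts [N, III.1] give
$$N\text{ nef on }W,\quad \pi_*N\preceq L\quad\Longrightarrow\quad N\preceq P.\tag{2.1}$$

The following construction goes back to Nakamaye and Hwang–Keum [HK]. Variants appear in [OA1] and [HLS].

**Lemma 2.1.** *For each $\lambda>0$ there is a dominant rational map $g_\lambda:W\dashrightarrow Z_\lambda$ with irreducible general fibres, such that the closure $F$ of the fibre through a very general point $x$ has the following properties.*

1. *Every curve $\gamma\ni x$ with $P\cdot\gamma\le\lambda\operatorname{mult}_x\gamma$ lies in $F$.*
2. *$\mu(P|_F)\le n\lambda$.*

*Moreover, $F$ increases with $\lambda$.*

*Proof.* Call a curve as in (1) *short at $x$*. A *chain from $x$* is a sequence of subvarieties $\{x\}=Y_0\subsetneq\dots\subsetneq Y_j$ of the following kind. Each $Y_{i+1}$ is the closure of the union of an irreducible family of curves $\gamma_t$, where $\gamma_t$ is short at a point $y_t$ and the points $y_t$ dominate $Y_i$.

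Fix a countable algebraically closed field of definition $k_0$ for $(W,P)$. The group $\operatorname{Aut}(\mathbf C/k_0)$ acts transitively on the points generic over $k_0$. Take such a point $x$, and let $F$ have maximal dimension among the ends of chains from $x$.

A curve short at a very general point $y\in F$ lies in $F$, since otherwise we could spread it out and lengthen the chain. By induction on the length, every chain from $y$ stays in $F$. As $y$ is also generic over $k_0$, some chain from $y$ has an end of dimension $\dim F$. That end is $F$.

Hence every generic point $x$ has a unique largest end $F_x$, and $F_y=F_x$ for very general $y\in F_x$. By uniqueness the Chow point of $F_x$ is defined over $k_0(x)$. This gives $g_\lambda$, property (1) and the monotonicity.

For (2), let $s$ be a nonzero section of $mP|_F$, and let $\gamma$ be short at a very general $y\in F$. Spread out $(y,\gamma,s)$ and differentiate in the parameters [EKL, Proposition 2.3]. We obtain a section that does not vanish on $\gamma$ and has multiplicity at least $\operatorname{mult}_ys-\operatorname{mult}_\gamma s$ at $y$. Intersecting with $\gamma$ gives
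$$\operatorname{mult}_\gamma s\ge\operatorname{mult}_ys-m\lambda.$$
So the multiplicity of $s$ drops by at most $m\lambda$ at each step of a chain from $y$ to $F$. There are at most $n$ steps. ■

We write $e(\lambda)=\dim F$.

**Proposition 2.1.** *Let $\kappa\ge8n^3$ and assume $0<e(\lambda)=e(\kappa\lambda)<n$. Put $g=g_\lambda$, and let $\mathcal F$ be the foliation by its fibres. Then there is a nef $\mathbf Q$-divisor $M$ on a smooth projective model $S$ of $Z_\lambda$ with $\varepsilon(M)\ge\kappa\lambda/2n$ such that, on $X$,*
$$g^*M\preceq2L,\qquad K_{\mathcal F}\preceq\frac{8n^2}{\kappa\lambda}L.$$

*Proof.* Choose $S$ so that the general fibres in $\bar X$ extend to a flat family $\mathcal U\subset\bar X\times S$, and let $W$ dominate $\mathcal U$. Put
$$e=e(\lambda),\qquad d=P^e\cdot F,\qquad M=\frac{g_*(P^{e+1})}{(e+1)d}.$$
For a curve $R\subset S$, flatness gives $(e+1)d\,(M\cdot R)=\bar L^{e+1}\cdot\mathcal U_R\ge0$. So $M$ is nef.

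*Step 1: the Seshadri constant.* Let $x$ be very general and let $R$ pass through $z=g(x)$. Let $\tilde R$ be its normalization, and let $Y$ be a resolution of the main component of $W\times_S\tilde R$. We leave $Y$ unchanged near the fibres $F_\beta\simeq F$ over the points $\beta$ above $z$. Let $m_\beta$ be the multiplicity of the branch $\beta$, so that $\sum m_\beta=\operatorname{mult}_zR$.

Principalize $\mathfrak m_x\mathcal O_Y$, and let $E$ be the resulting divisor. A general member of a covering family of curves either misses $E$, or maps birationally to a curve through $x$ not contained in $F$. Since $e(\kappa\lambda)=e$, Lemma 2.1(1) shows that $P-\kappa\lambda E$ is pseudo-effective. As $P|_Y$ is big, there is an effective $G\sim_{\mathbf Q}P|_Y$ whose pull-back contains $(\kappa-n)\lambda E$.

At the point of $F_\beta$ over $x$ we have $\mathfrak m_x\mathcal O_Y=(u^{m_\beta},w_1,\dots,w_e)$, where $u=0$ defines $F_\beta$. Let $r_\beta$ be the coefficient of $F_\beta$ in $G$. Then $(G-r_\beta F_\beta)|_{F_\beta}\sim_{\mathbf Q}P|_F$ has multiplicity at least $(\kappa-n)\lambda-r_\beta/m_\beta$ at $x$. By Lemma 2.1(2), $r_\beta\ge(\kappa-2n)\lambda m_\beta$. Therefore
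$$(e+1)d\,(M\cdot R)=P^e\cdot G\ge d(\kappa-2n)\lambda\operatorname{mult}_zR,$$
and $\varepsilon(M)\ge\Lambda:=\kappa\lambda/2n$.

*Step 2: a bound for $K_{\mathcal F}$.* The divisor $K_S+(2n/\Lambda)M$ is pseudo-effective. Otherwise it is negative on a covering family, and bend-and-break [MM, Theorem 5] gives a rational curve of $M$-degree less than $\Lambda$ through a very general point.

On $W$ we have $K_{\mathcal F}\preceq K_W-g^*K_S$. Pushing forward to $X$ gives
$$K_{\mathcal F}\preceq(2n/\Lambda)\,g^*M.\tag{2.2}$$

*Step 3: a bound for $M$.* For large divisible $m$, the direct image $\mathcal V_m$ of $\mathcal O_{\mathcal U}(m\bar L)$ on $S$ is locally free. By [KM], $c_1(\mathcal V_m)/(m\operatorname{rk}\mathcal V_m)$ tends to $M$.

Outside a subset of codimension two in $W$, take jets along $\mathcal F$ of order $l=\lceil n\lambda m\rceil$. This maps $g^*\mathcal V_m$ to a bundle with graded pieces
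$$\operatorname{Sym}^j\mathcal F^\vee\otimes\mathcal O(mP),\qquad 0\le j\le l.$$
The map is injective by Lemma 2.1(2).

Let $\alpha$ be a movable curve class on $W$. Since $K_W$ is effective, every torsion-free quotient of $\Omega^1_W$ has pseudo-effective determinant [CP, Theorem 1.3]. So all Harder–Narasimhan $\alpha$-slopes of $\mathcal F^\vee$ lie in $[0,K_{\mathcal F}\cdot\alpha]$. Maximal slopes are additive in tensor products [GKP], so the slope of $g^*\mathcal V_m$ is at most $(mP+lK_{\mathcal F})\cdot\alpha$.

Let $m\to\infty$ and push forward to $X$. With (2.2) we get
$$g^*M\preceq L+n\lambda K_{\mathcal F}\preceq L+\frac{4n^3}{\kappa}g^*M.$$
Hence $g^*M\preceq2L$, and (2.2) gives the last assertion. ■

The next lemma will show that a divisor coming from the base is never big when the fibres are small. The claim in its proof is a form, with coefficients, of a lemma on algebraically integrable foliations (cf. [AD]).

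**Lemma 2.2.** *There is $c_n\in(0,1]$ with the following property. Let $X'$ be a $\mathbf Q$-factorial Calabi–Yau $n$-fold. Let $g:X'\dashrightarrow S$ be dominant, with foliation $\mathcal F$ and irreducible general fibre $F$ of dimension $0<e<n$. If $X'$ has a big effective $\mathbf Q$-divisor $V$ with no component dominating $S$, then $\operatorname{vol}(K_{\mathcal F}|_F)\ge c_n$.*

*Proof.* Let $p:\Gamma\to X'$ be the normalized graph of $g$, and write $p^*K_{\mathcal F}=K_{\mathcal F_\Gamma}+B$ with $B$ exceptional. We claim that every exceptional prime divisor $E$ dominating $S$ has coefficient $b\ge1$ in $B$.

The claim is local near the generic point of $p(E)$. Passing to a cover of $X'$ étale in codimension one multiplies $b-1$ by a ramification index. So we may assume that $X'=\operatorname{Spec}R$ and that $\mathcal O(-K_{\mathcal F})$ is generated by an $e$-vector field $\xi$. Then $b\in\mathbf Z$.

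At a general point of $E$ choose coordinates $(u_1,\dots,u_e,z)$, with $z$ pulled back from $S$ and $E=\{u_1=0\}$. Since $p$ is finite on the fibres of $g$, we may take $u_2,\dots,u_e\in R$. By normality,
$$\partial=\xi(\,\cdot\,,u_2,\dots,u_e)=(\text{unit})\,u_1^b\,\partial/\partial u_1$$
is a derivation of $R$.

Suppose $b\le0$. Then $\partial$ lowers every positive order along $E$ by exactly $1-b$. Orders of elements of $R$ are non-negative, so they are all divisible by $1-b$. As $R$ generates the function field, $b=0$, and some element of $R$ has order one. Take it as $u_1$. After inverting $\partial u_1$, the derivation $\partial/\partial u_1$ preserves $R$.

The Taylor coefficients in $u_1$ of any element of $R$ are therefore constant on the fibres of $E\to p(E)$. These fibres have positive dimension, so $p$ is not generically finite. This contradiction proves the claim.

Regard $F$ as a general fibre of $\Gamma\to S$. Then $p^*K_{\mathcal F}|_F\sim_{\mathbf Q}K_F+B|_F$, and $p^*V|_F$ is big and supported on $B|_F$. Let $\tilde F$ be a log resolution. Let $\tilde B$ be the reduced divisor formed by the exceptional divisors and the preimage of $\operatorname{Supp}B|_F$.

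The divisor $K_{\tilde F}$ is effective, because a resolution of $X'$ has a nonzero top form. So $K_{\tilde F}+\tilde B$ is big. By the claim, its volume is at most $\operatorname{vol}(K_F+B|_F)$. Volumes of log canonical pairs of log general type with reduced boundary are bounded below in each dimension [HMX, Theorem 1.3]. ■

## 3. Balanced polarizations

We measure $L$ by an invariant that is comparable to $\mu$ and is computed, up to a small error, by divisors from the base of $g_\lambda$.

**Definition 3.1.** A *piece* is a divisor $h^*M$ on $X$, where $h:X\dashrightarrow S$ is dominant, $S$ is smooth projective of positive dimension, and $M$ is a nef and big $\mathbf Q$-divisor on $S$. Its *weight* is $\varepsilon(M)$. We put
$$\sigma(L)=\sup\Bigl\{\sum\varepsilon(M_i)\ \Big|\ \sum h_i^*M_i\preceq L\Bigr\},$$
where the supremum is over finite collections of pieces.

**Lemma 3.1.** *There is $C_1=C_1(n)$ such that $\varepsilon(L)\le\sigma(L)\le\mu(L)\le C_1\sigma(L)$.*

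*Proof.* The first inequality holds because $\pi_*P$ is a piece. The second follows from the superadditivity of $\mu$.

For the third, put $\kappa=8n^3$ and $\lambda_j=\mu(L)/(2n\kappa^j)$. By Lemma 2.1(2), $e(\lambda_0)<n$. Hence $e(\lambda_j)=e(\lambda_{j+1})$ for some $j<n$. If this number is zero, then $\sigma(L)\ge\varepsilon(L)\ge\lambda_j$. Otherwise Proposition 2.1 gives $\sigma(L)\ge\lambda_j/4n$. ■

From now on we fix
$$\tau=\frac1{n4^n},\qquad \kappa=\frac{16n^3}{\tau c_n},\qquad C_2=\frac{4n\kappa^n}{\tau}.$$

**Proposition 3.1.** *If $\sigma(L)\ge C_2\varepsilon(L)$, there is a $\mathbf Q$-divisor $L'\succeq\tau L$ with*
$$\operatorname{vol}(L')\ge(4\tau)^n\operatorname{vol}(L),\qquad \sigma(L')\le\tau\bigl(\sigma(L)+C_2\varepsilon(L)\bigr).$$

*Proof.* Put $\lambda_j=2\varepsilon(L)\kappa^j$. Then $e(\lambda_0)>0$. Also $e(\lambda_n)<n$, since $n\lambda_n<\sigma(L)\le\mu(L)$. So Proposition 2.1 applies to $\lambda=\lambda_j$ for some $j<n$. Let $g$, $F$ and $\mathcal F$ be as there.

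Choose pieces with $\sum h_i^*M_i\preceq L$ and total weight at least $\sigma(L)-n\lambda$. By (2.1), the sum of the pull-backs of the $M_i$ to $W$ is $\preceq P$. This remains true on a very general $F$. If $h_i$ is not constant on $F$, the pull-back of $M_i$ to $F$ has $\mu\ge\varepsilon(M_i)$. By Lemma 2.1(2), such pieces have total weight at most $n\lambda$.

Let $V$ be the sum of the other pieces. Their total weight is at least $\sigma(L)-2n\lambda$, and $V$ is $\mathbf Q$-linearly equivalent to an effective divisor not dominating the base of $g$. Put
$$L'=L-(1-\tau)V.$$
Then $\tau L\preceq L'\preceq L$. Adding the pieces of $(1-\tau)V$ to a collection for $L'$ gives a collection for $L$. Hence
$$\sigma(L')\le\sigma(L)-(1-\tau)(\sigma(L)-2n\lambda)\le\tau\sigma(L)+\tau C_2\varepsilon(L).$$

Let $P'$ be the positive part of $\pi^*L'$. By (2.1), $\tau P\preceq P'\preceq P$. We claim that $P-P'$ is not big.

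Suppose it is. Pushing forward to $X'=X_{L'}$ shows that the image of $L-L'=(1-\tau)V$ is big. So $\operatorname{vol}(K_{\mathcal F}|_F)\ge c_n$ on $X'$, by Lemma 2.2. On the other hand, Proposition 2.1 gives
$$K_{\mathcal F}\preceq\frac{8n^2}{\kappa\lambda\tau}L'$$
on $X$, and hence on $X'$. Since $P'^e\cdot F\le P^e\cdot F\le(n\lambda)^e$, we obtain
$$\operatorname{vol}(K_{\mathcal F}|_F)\le\Bigl(\frac{8n^3}{\kappa\tau}\Bigr)^e=(c_n/2)^e<c_n.$$
This contradiction proves the claim.

Siu's bigness criterion [Laz, Theorem 2.2.15] now gives
$$P^n\le nP^{n-1}\cdot P'\le n\tau^{1-n}P'^n.$$
Finally, $\tau^{n-1}/n=(4\tau)^n$. ■

*Proof of Theorem 1.3.* By [BCHM] we may replace $X$ by a $\mathbf Q$-factorial terminal crepant model. Put
$$a(L)=\operatorname{vol}(L)^{1/n}/\sigma(L).$$
By Lemma 3.1, $\varepsilon(L)/\sigma(L)\le a(L)\le C_1$.

Fix $A\ge C_2$. Starting from a big divisor $L_0$, put $L_{i+1}=L_i'$ as long as $\sigma(L_i)\ge A\varepsilon(L_i)$. Each step at least doubles $a$, so the process stops. The last divisor $L$ satisfies
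$$\operatorname{vol}(L)\le(C_1A)^n\varepsilon(L)^n.\tag{3.1}$$
Taking $A=C_2$ and rescaling so that $1<\varepsilon(L)\le2$ proves the first assertion.

For the second, let $D_X=\pi_*D$, a piece of weight at least one. Put
$$t(L)=\max\{t\mid tD_X\preceq L\},\qquad b(L)=t(L)/\sigma(L)\le1.$$

We first choose $L_0$. Let $G$ be very ample on $X$, and let $S\sim_{\mathbf Q}G+mD_X$ be effective. Let $F$ now be the fibre of $f$ through a very general point $x$, and put $e=n-k$. Take a general complete intersection curve $C\subset\hat Z$ through $f(x)$, and write $S|_{f^{-1}(C)}=rF+S'$ with $F\not\subset S'$.

Intersecting with $G^e$ gives $r\le mv+O(1)$ as $m\to\infty$. Restricting $S'$ to $F$ gives $\operatorname{mult}_xS'\le G^e\cdot F$. Thus $\mu(G+mD_X)\le mv+O(1)$. For large $m$, the divisor $L_0=G+mD_X$ has $b(L_0)\ge1/2v$.

At each step of the process, Proposition 3.1 gives
$$b(L_i)-b(L_{i+1})\le C_2\frac{\varepsilon(L_i)}{\sigma(L_i)}\le C_2\min\{a(L_i),1/A\}\le C_2\sqrt{a(L_i)/A}.$$
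The numbers $a(L_i)$ at least double and stay below $C_1$. So the total loss is at most $4C_2\sqrt{C_1/A}$. Choose $A=A(n,v)$ to make this at most $1/4v$.

The last divisor then has $t(L)\ge\sigma(L)/4v\ge\varepsilon(L)/4v$. After rescaling so that $1<\varepsilon(L)\le2$, (2.1) gives $D\preceq4vP$. Hence $(P+D)^n\le(1+4v)^nP^n$, which is bounded by (3.1). ■

## 4. Transcendental cohomology and the diagonal

For a smooth projective $d$-fold $Y$, let $T(Y)\subset H^d(Y,\mathbf Q)$ be the smallest Hodge substructure whose complexification contains $H^{d,0}$. It is a birational invariant. By minimality, it is killed by pull-back along any non-dominant morphism from a smooth projective variety. In particular, it is killed by divisor classes.

**Definition 4.1.** A semiample and big $\mathbf Q$-divisor $N$ on a projective variety $Y$ *cuts out the diagonal* $\Delta$ if there are an integer $q>0$, an ideal $\mathfrak b$ on $Y\times Y$ and a closed subset $B\subsetneq Y$ with the following properties. We write $N_i$ for the pull-back from the $i$-th factor.

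1. $qN$ is Cartier and free, and $\mathfrak b\otimes\mathcal O(qN_1+qN_2)$ is globally generated.
2. The zero set of $\mathfrak b$ lies in $\Delta\cup(B\times Y)\cup(Y\times B)$.
3. $\mathfrak b$ vanishes to order at least $q$ at the generic point of $\Delta$.

**Lemma 4.1.** *Let $\bar L$ be an ample $\mathbf Q$-divisor on a Calabi–Yau $n$-fold $\bar X$ with $\varepsilon(\bar L)>1$. Then $2(n+1)\bar L$ cuts out the diagonal.*

*Proof.* For large divisible $m$ there is a dense open set $U\subset\bar X_{\rm reg}$ such that, for $x\in U$, the divisor $m\bar L$ generates $m$-jets at $x$ and $\mathfrak m_x^m\otimes\mathcal O(m\bar L)$ is globally generated. Taking products of sections, we see that
$$H^0(2m\bar L)\to\mathcal O/\mathfrak m_x^m\oplus\mathcal O/\mathfrak m_y^m$$
is surjective for distinct $x,y\in U$.

Put $R=\binom{n+m-1}{n}$. As $K_{\bar X}\sim0$, the bundle of $(m-1)$-jets of $2m\bar L$ has determinant $2mR\bar L$ on $\bar X_{\rm reg}$. So the $2R\times2R$ minors of the above map extend to sections of $2mR(\bar L_1+\bar L_2)$. Let $\mathfrak b$ be the ideal they generate.

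Fix $x\in U$. Any $2R$-dimensional space of sections contains $R$ independent sections vanishing to order $m$ at $x$. Their derivatives of order $j$ vanish there to order $m-j$. So, as a function of $y$, each minor vanishes at $y=x$ to order at least
$$\sum_{\alpha\in\mathbf N^n,\ |\alpha|<m}(m-|\alpha|)=\binom{n+m}{n+1}\ge\frac{mR}{n+1}.$$
Take $q=mR/(n+1)$. ■

We quote three estimates for the Hodge norm, that is, the $L^2$-norm of the harmonic representative.

**Lemma 4.2** ([HLS, Lemma 2.7], after [OA2]). *Let $(M,\omega)$ be a compact connected Kähler manifold of dimension $2d$, and let $h:M\to Y$ be a surjection onto a compact manifold of dimension $d$. Let $\alpha$ be a smooth closed semipositive $(1,1)$-form on $Y$. Put $\eta=h^*\alpha$ and $\omega_R=\omega+R\eta$ for $R\ge1$, and let $\|\cdot\|_R$ be the Hodge norm of $\omega_R$.*

1. *For $z\in H^{d,d}(M)$ we have $\|z\|_R^2\le(-1)^d\int z\bar z+\|[\omega_R]z\|_R^2$.*
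2. *If $w\in H^{d,d}(M)$ and $\int\eta^dw=0$, then $\|w\|_R^2\le R^{d-\nu}\|w\|_1^2$, where $\nu=\binom{2d}{d}^{-1}$.*
3. *If $u\in H^{1,1}(M,\mathbf R)$ has squared Hodge norm at most $K$ on the general fibres of $h$, then $\|u[\eta]^d\|_R^2\le\frac{(2d)!}{d!}\bigl(\int_Y\alpha^d\bigr)KR^{-d}$.*

**Proposition 4.1.** *Let $Y$ be a smooth projective variety of dimension $d\ge2$. If $N$ cuts out the diagonal and $N^d\le V$, then $\dim T(Y)\le C(d,V)$.*

*Proof.* In this proof, $C$ denotes constants depending on $d$ and $V$.

Let $M\to Y\times Y$ be a log resolution of $\mathfrak b$ by blow-ups over its zero set. Write $\mathfrak b\mathcal O_M=\mathcal O(-qE)$. Then $Q=N_1+N_2-E$ is semiample. For a divisor $G$ supported on $E$, let $G_\Delta$ be the part whose components map onto $\Delta$. After enlarging $B$, the other components map into $(B\times Y)\cup(Y\times B)$.

Let $M_x$ be a general fibre of the first projection. On $M_x$, the divisor $E_\Delta$ lies over $x$ and is disjoint from $E-E_\Delta$. The number
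$$m=E_\Delta\cdot Q^{d-1}\cdot M_x$$
is $q^{-d}$ times the multiplicity of the ideal $\mathfrak b|_{\{x\}\times Y}$ at $x$. Thus $1\le m\le N^d$.

Put $r=\dim T(Y)$. Choose a basis $u_j$ of $T(Y)_{\mathbf C}$ consisting of classes of pure type, orthonormal for the Hodge form. Put
$$z=\sum c_j\,u_j\boxtimes\bar u_j,\qquad\text{where } |c_j|=1,\quad c_j\int u_j\bar u_j=1,$$
and pull $z$ back to $M$. Then $|\int z\bar z|=r$.

The class $z$ is killed by divisors from the two factors, and it vanishes on the components of $E-E_\Delta$. Its restriction to $\Delta$ is $r$ times the class of a point. Therefore
$$G\cdot z=\frac r{N^d}\,G_\Delta\cdot N_1^d\tag{4.1}$$
for every $G$ supported on $E$.

Put $\theta=(Q^d\cdot M_x)/N^d\in[0,1]$ and $w=Q^d-\theta N_2^d$. Then $\int N_1^dw=0$, and (4.1) gives
$$\int zw=-\int zEQ^{d-1}=-rm.$$

Choose an ample class $A_1+A_2-G$ on $M$, with $A$ a divisor on $Y$ and $G$ supported on $E$. Let $\omega$ be the sum of semipositive forms in $Q$ and $N_2$ and a Kähler form in $\delta(A_1+A_2-G)$, for small $\delta>0$. Let $\alpha$ be a semipositive form in $N$.

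The forms representing $Q$ and $N_2$ are pointwise dominated by $\omega_1$, and the volume of $\omega_1$ is bounded. Hence $\|w\|_1^2\le C$.

On $M_x$, the squared norm of a real $(1,1)$-class $u$ is
$$-\frac{u^2\omega^{d-2}}{(d-2)!}+\frac{d\,(u\,\omega^{d-1})^2}{(d-1)!\,\omega^d}.$$
Take $u=E_\Delta+\delta G_\Delta$ and let $\delta\to0$. Both $-u^2\omega^{d-2}$ and $u\omega^{d-1}$ tend to $m$, while $\omega^d\ge N^d$. So this norm is bounded for small $\delta$. By (4.1), $[\omega_R]z=-(r/N^d)\,uN_1^d$.

Lemma 4.2 now gives
$$r^2\le\|w\|_R^2\,\|z\|_R^2\le CR^{d-\nu}\bigl(r+Cr^2R^{-d}\bigr).$$
Choose $R$ with $C^2R^{-\nu}\le1/2$. Then $r\le2CR^d$. ■

## 5. Singular fibres and monodromy

In this section $Y$ is a smooth projective $d$-fold and $g:Y\to\mathbf P^1$ is surjective. Its fibres need not be connected.

Over the regular values, the local system $R^{d-1}g_*\mathbf Q$ is semisimple, and its isotypic components $\mathbf V_\alpha$ are variations of Hodge structure [De, §4.2]. Let $S_\alpha$ be the set of points at which $\mathbf V_\alpha$ has nontrivial local monodromy.

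By Saito's theorem [Sa, 5.3.1], the filtered direct image of $\omega_Y$ is strict, and $\mathcal M=\mathcal H^0g_+\omega_Y$ underlies a polarizable Hodge module. So $\mathcal M$ is the direct sum of the intermediate extensions $\mathcal M_\alpha$ of the $\mathbf V_\alpha$ and a summand with finite support.

The lowest step $F_{-d}\mathcal M=g_*\omega_Y$ is torsion-free, so it lies in $\bigoplus\mathcal M_\alpha$. Every holomorphic $d$-form $\Omega$ on $Y$ thus decomposes as $\sum\Omega_\alpha$, where $\Omega_\alpha$ is a holomorphic $d$-form defining a section of $\mathcal M_\alpha$.

The next argument uses Laumon's formula in the manner of Popa and Schnell [PS].

**Lemma 5.1.** *If $y$ is a critical point of $g$ and $\Omega_\alpha(y)\ne0$, then $g(y)\in S_\alpha$.*

*Proof.* Choose a coordinate $t$ at $g(y)$, and let $\xi$ be the symbol of $\partial_t$. By strictness and Laumon's formula (see [PS]), $\operatorname{Gr}^F\mathcal M=R^0g_*\mathcal K$, where
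$$\mathcal K=\bigl[\mathcal O_Y[\xi]\to\Omega^1_Y[\xi]\to\dots\to\Omega_Y^d[\xi]\bigr]$$
is placed in degrees $-d,\dots,0$ and has differential $\xi\,dg\wedge$.

Suppose $g(y)\notin S_\alpha$. Then $\mathcal M_\alpha$ is $\mathcal O$-coherent near $g(y)$. Hence $\xi^j\Omega_\alpha=0$ in $\operatorname{Gr}^F\mathcal M$ for large $j$. Applying the natural map $R^0g_*\mathcal K\to g_*\mathcal H^0(\mathcal K)$, we find that $\Omega_\alpha\in dg\wedge\Omega_Y^{d-1}$ near $y$. This is impossible, since $dg(y)=0$ and $\Omega_\alpha(y)\ne0$. ■

**Corollary 5.1.** *If $K_Y\sim0$, a fibre of $g$ is smooth if and only if its local monodromy on $H^{d-1}$ is trivial.* ■

Now choose the coordinate $t$ on $\mathbf P^1$ so that $\infty$ is a regular value. For a regular value $a\in\mathbf C$, let $Y_a\to Y$ be the double cover defined by $\zeta^2=t-a$. It is smooth and irreducible.

**Proposition 5.1.** *Let $\Omega$ be a holomorphic $d$-form on $Y$, and let $s$ be the number of critical values of $g$ on $\{\Omega\ne0\}$. Then $s\le\dim T(Y_a)$ for very general $a$.*

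*Proof.* Let $I$ be the set of $\alpha$ with $\Omega_\alpha\ne0$ and $S_\alpha\ne\emptyset$. By Lemma 5.1, $s\le\sum_{\alpha\in I}\operatorname{Card}S_\alpha$.

Let $\mathbf L_a$ be the rank one local system with monodromy $-1$ at $a$ and $\infty$. Put
$$H_\alpha(a)=H^1\bigl(\mathbf P^1,j_*(\mathbf V_\alpha\otimes\mathbf L_a)\bigr),$$
where $j$ is the inclusion of the open set on which these local systems are defined. By [Zu], [Sa], the sum $\bigoplus H_\alpha(a)$ is a direct summand of the Hodge structure $H^d(Y_a,\mathbf Q)$. For $\alpha\in I$, the holomorphic form $\Omega_\alpha/\zeta$ gives a nonzero class of type $(d,0)$ in $H_\alpha(a)$.

Let $T_\alpha(a)\ne0$ be the Hodge substructure generated by the $(d,0)$-part of $H_\alpha(a)$. Then
$$\dim T(Y_a)\ge\sum_{\alpha\in I}\dim T_\alpha(a).$$

As $a$ varies, the $H_\alpha(a)$ form a variation of Hodge structure. On the universal cover of the parameter space, the condition that a given rational subspace be a Hodge substructure containing the $(d,0)$-part is closed analytic. There are countably many such subspaces. Hence $T_\alpha(a)$ is monodromy invariant for very general $a$.

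The irreducible summands $\mathbf W$ of $\mathbf V_\alpha\otimes\mathbf C$ are Galois conjugate. So each has nontrivial local monodromy exactly on $S_\alpha$. This set has at least two points, because the product of the local monodromies is trivial.

The local system $a\mapsto H^1(\mathbf P^1,j_*(\mathbf W\otimes\mathbf L_a))$ is Katz's middle convolution of $\mathbf W$. Middle convolution preserves irreducibility for local systems with at least two finite singular points ([Ka, §§2.8–2.9], [DR]). By the Euler characteristic formula, its rank is
$$\sum_{p\in S_\alpha}\operatorname{rk}(\gamma_p-1)\ge\operatorname{Card}S_\alpha,$$
where $\gamma_p$ is the local monodromy of $\mathbf W$.

Thus $H_\alpha(a)_{\mathbf C}$ is a sum of irreducible representations of dimension at least $\operatorname{Card}S_\alpha$. It follows that $\dim T_\alpha(a)\ge\operatorname{Card}S_\alpha$. ■

## 6. Bounding the number of singular fibres

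*Proof of Theorem 1.2.* Let $(\bar X,\bar L)$, $W$, $P$ and $D$ be given by the second part of Theorem 1.3. Let $C\subset\hat Z$ be the intersection of $k-1$ general members of $|H|$, with $C=Z$ if $k=1$. It lies in the smooth locus where $\hat Z$ and $Z$ agree and over which $f$ is flat. It meets $\Sigma_f$ in $\Sigma_f\cdot H^{k-1}$ distinct points.

By Bertini's theorem, $X_C=f^{-1}(C)$ has canonical singularities and is smooth along $X_{\rm reg}$. Its dimension is $d=n-k+1\ge2$. Over each point of $C\cap\Sigma_f$, the map $X_C\to C$ has a critical point in the smooth locus of $X_C$. By adjunction $\omega_{X_C}\simeq f^*\mathcal O_C((k-1)H)$, so some section $\Omega$ vanishes at none of these critical points.

Let $Y$ be a resolution of $X_C$ that is an isomorphism over the smooth locus. Then $\Omega$ is holomorphic on $Y$. Let $g:Y\to\mathbf P^1$ be the composite with a linear projection $C\to\mathbf P^1$ of degree $v$. Proposition 5.1 gives, for very general $a$,
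$$\Sigma_f\cdot H^{k-1}\le v\dim T(Y_a).\tag{6.1}$$

Since $T$ is a birational invariant, we may now replace $Y$ by the preimage of $C$ in $W$. Let $F_a$ be the class of a fibre of $\zeta:Y_a\to\mathbf P^1$, so that $2F_a$ is the pull-back of $D$. On $Y_a$ put
$$N=2(n+1)P+F_a.$$

We claim that $N$ cuts out the diagonal. Let $\mathfrak b$ and $q$ be given by Lemma 4.1, and consider the ideal
$$\mathfrak b\,\mathcal O_{Y_a\times Y_a}+(\zeta_1-\zeta_2)^q,$$
where the second summand is pulled back from the diagonal of $\mathbf P^1\times\mathbf P^1$. Both summands are globally generated after twisting by $q(N_1+N_2)$. Both vanish to order at least $q$ along the diagonal.

As $C$ is general, $Y$ meets the open set on which $W\to\bar X$ is an isomorphism and which lies over the set $U$ of Lemma 4.1. Over this set, a common zero of the two summands is a pair of points with the same image in $Y$ and the same value of $\zeta$. The two points are then equal. This proves the claim.

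Finally,
$$N^d\le2(2n+2)^d\,(P+D)^d\cdot D^{k-1}\le2(2n+2)^d(P+D)^n\le C(n,v).$$
By Proposition 4.1, $\dim T(Y_a)\le C(n,v)$. The theorem follows from (6.1). ■

*Proof of Theorem 1.1.* Since $K_X\equiv0$, it is torsion. Let $X'\to X$ be the cyclic étale cover with $K_{X'}\sim0$, and let $X'\to C'\to\mathbf P^1$ be the Stein factorization.

The Albanese map of $X'$ is surjective, so $C'$ has genus at most one. It therefore has a very ample divisor of degree at most three, and Theorem 1.2 bounds the number of singular fibres of $X'\to C'$.

The cover $C'\to\mathbf P^1$ is Galois, so it has at most four branch points by the Hurwitz formula. Over any other point, the fibre of $X$ is singular if and only if the fibres of $X'$ above it are singular. ■

*Proof of Corollary 1.1.* By [HLS, Theorem 1.7(ii)], a rationally connected base of a fibration of a Calabi–Yau $n$-fold is isomorphic in codimension one to a normal projective variety with a very ample divisor $H$ satisfying $H^k\le C(n)$. Apply Theorem 1.2. ■
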